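\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corAone}{Corollary A1}
\newtheorem*{corAtwo}{Corollary A2}
\newtheorem*{corBone}{Corollary B1}
\newtheorem*{corBtwo}{Corollary B2}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bg}{\mathbf g}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bl}{\boldsymbol\ell}
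\newcommand{\ex}{\operatorname{ex}}

\title{\bfseries Multiple ergodic averages along functions from a Hardy field:\\ density bounds and pointwise convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bergelson, Moreira and Richter proved a Szemer\'edi theorem and a mean convergence theorem along functions from a Hardy field. We prove quantitative and pointwise versions for families that stay away from polynomials. The functions may have the same growth and may be linearly dependent. For example, let $f_1,\dots,f_k$ be linear combinations of powers $t^\beta$ with positive non-integer exponents. Then:
\begin{itemize}
\item if the coefficients are rational and the span has dimension $m$, a subset of $\{1,\dots,X\}$ with no pattern $\{a,a+[f_1(n)],\dots,a+[f_k(n)]\}$ has density at most $\exp(-(\log_{m+3}X)^c)$;
\item if the $f_i$ are linearly independent, the limit formula of Bergelson, Moreira and Richter holds almost everywhere for the weight $W(t)=\log\log t$.
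\end{itemize}
For arithmetic progressions with difference $[n^\beta]$ we prove more, for every non-integer $\beta>0$. They obey density bounds of the same shape as unrestricted progressions, and Bourgain's double recurrence theorem holds along $[n^\beta]$ for ordinary averages.
\end{abstract}

\tableofcontents

\section{Introduction}

The two main theorems of \cite{BMR} give no density bounds and say nothing about individual orbits. In this paper we obtain both kinds of information for a large class of non-polynomial families.

We write $[x]=\lfloor x+1/2\rfloor$, and $\log_j$, $\exp_j$ for the $j$-fold iterates of $\log$, $\exp$. The notation $f\prec g$ means $f/g\to0$. The symbol $\E$ denotes an average, and $n\sim N$ means $N<n\le 2N$. The functions $f_i$ always have polynomial growth and belong to one Hardy field $\mathcal H$, that is, a field of germs at $+\infty$ closed under differentiation.

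\subsection{Combinatorial results}

We are concerned with configurations
\begin{equation}\label{eq:pattern}
\{a,\ a+[f_1(n)],\dots,a+[f_k(n)]\}.
\end{equation}

\begin{theorem}[{\cite[Theorem A]{BMR}}]\label{thm:BMR}
Assume one of the following.
\begin{enumerate}
\item[(1)] $|f-q|\to\infty$ for every non-trivial linear combination $f$ of the $f_i$ and every $q\in\Z[t]$.
\item[(2)] The real polynomials that are within $o(1)$ of the span of the $f_i$ lie in the span of a jointly intersective family.
\end{enumerate}
Then every set of positive upper density contains a configuration \eqref{eq:pattern}.
\end{theorem}

Progressions with difference $[f(n)]$ had been treated earlier by Frantzikinakis and Wierdl \cite{FW}, also without bounds. For polynomial patterns there is a substantial quantitative theory; see for instance \cite{Pel,PP,AS}. For non-polynomial patterns with at least three points, the closest result known to us is Daskalakis's quantitative Roth theorem with differences $\lfloor n^\beta\rfloor$ for $1<\beta<23/22$ \cite{Das2}.

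\begin{definition}
A function $f\in\mathcal H$ is \emph{fractional} if $t^{j-1}\prec|f(t)|\prec t^j$ for some $j\in\N$ and $t^\eps\prec|f(t)|$ for some $\eps>0$. The family $f_1,\dots,f_k$ has \emph{Property (F)} if every function in its real span is either fractional or $O(t^{-\eps})$ for some $\eps>0$.
\end{definition}

Such a family can be written as
\begin{equation}\label{eq:basis}
f_i(t)=\lambda_i(\bg(t))+O(t^{-\eps}),\qquad \bg=(g_1,\dots,g_m),
\end{equation}
where the $\lambda_i$ are linear forms spanning the dual of $\R^m$ and every non-trivial combination of the $g_l$ is fractional. We call $m$ the \emph{rank} and assume $m\ge1$. The family is \emph{rational} if the $\lambda_i$ can be chosen with integer coefficients. It is \emph{independent} if $m=k$, and in that case we take $g_i=f_i$.

Property (F) implies condition (2), and independent families also satisfy condition (1). Any family of linear combinations of powers with positive non-integer exponents has Property (F), and it is rational if the coefficients are. Another example is $t\log t,\ t^{3/2},\ t^{3/2}\log t$.

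Let $\rho_k(S)$ be the largest density of a subset of $\{1,\dots,S\}$ with no $k$-term arithmetic progression.

\begin{thmA}
Let $f_1,\dots,f_k$ be a rational family of rank $m$ with Property (F). There is $c>0$ such that the following holds for all large $X$. If $E\subset\{1,\dots,X\}$ contains no configuration \eqref{eq:pattern} with $n\ge\log X$, then:
\begin{enumerate}
\item[(i)] $|E|/X\le\exp(-(\log_{m+3}X)^c)$.
\item[(ii)] If the family is independent, $|E|/X\le\exp(-(\log_3X)^c)$.
\item[(iii)] If $f_i=if$ for $i=1,\dots,k$, then
$|E|/X\le4\rho_{k+1}\big(\lfloor\exp((\log X)^c)\rfloor\big)$.
The same bound holds for the configuration $\{a,a+[f(n)],\dots,a+k[f(n)]\}$.
\end{enumerate}
\end{thmA}

For the last configuration the extremal density is at least $\rho_{k+1}(X)$. So part (iii) is best possible up to the factor $4$ and the value of $c$, whatever the true order of $\rho_{k+1}$ may be. The bounds of \cite{KM,GT17,LSS2} give the following.

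\begin{corAone}
Let $\beta>0$ be a non-integer. A subset of $\{1,\dots,X\}$ with no $k$-term progression of difference $\lfloor n^\beta\rfloor$, $n\in\N$, has density $O(\exp(-(\log X)^c))$ if $k=3$, $O((\log X)^{-c})$ if $k=4$, and $O(\exp(-(\log\log X)^c))$ for every $k$.
\end{corAone}

Part (i) also applies to patterns of consecutive values, as in \cite[Corollary A4]{BMR}.

\begin{corAtwo}
Let $\beta>0$ be a non-integer and $k\in\N$. A subset of $\{1,\dots,X\}$ with no configuration $\{a,a+[n^\beta],a+[(n+1)^\beta],\dots,a+[(n+k)^\beta]\}$ has density $O(\exp(-(\log_{\lceil\beta\rceil+3}X)^c))$.
\end{corAtwo}

\subsection{Ergodic results}

A \emph{system} is an invertible probability preserving system $(\Omega,\mathcal B,\mu,T)$. We write $h^*$ for the projection of $h$ onto the invariant functions. Theorem B of \cite{BMR} says that, for a weight $W$ compatible with the $f_i$ and $w(n)=W(n+1)-W(n)$, the averages
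\begin{equation}\label{eq:weighted}
\frac1{W(N)}\sum_{n\le N}w(n)\,T^{[f_1(n)]}h_1\cdots T^{[f_k(n)]}h_k
\end{equation}
converge in $L^2$. Under condition (1) the limit is $h_1^*\cdots h_k^*$. The compatibility assumption has since been relaxed \cite{Tsi,BR}, and there are extensions to commuting transformations \cite{DKKST,FK2}. These results concern norm or weak limits.

Much less is known pointwise. Bourgain \cite{Bou} treated two linear iterates, and Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} treated polynomials of distinct degrees. Double recurrence along $\lfloor n^\beta\rfloor$ was studied by Daskalakis \cite{Das1} for $\beta<23/22$ and by Xiao \cite{Xiao} for $\beta<2$. Bergelson, Mondal and Son \cite{BMS} obtained weighted pointwise theorems for one iterate, and for several iterates in special systems such as rotations.

Our main result consists of two estimates that are uniform in the system. With the notation \eqref{eq:basis}, put
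\[
V(u)=T^{[\lambda_1(u)]}h_1\cdots T^{[\lambda_k(u)]}h_k\qquad(u\in\R^m).
\]
Fix $d\in\N$ with $|\bg(t)|\ll t^{d-1}$, let $L_j=2^{2^j}$, and define
\[
\mathcal E_N=\Big|\E_{n\sim N}\prod_{i=1}^kT^{[f_i(n)]}h_i-\E_{u\in[0,N^d]^m}V(u)\Big|.
\]

\begin{thmB}
Let $f_1,\dots,f_k$ have Property (F). There is $c>0$ such that the following hold, uniformly over all systems and all $h_1,\dots,h_k$ bounded by $1$.
\begin{enumerate}
\item[(i)] For all $J\ge2$,
\[
\frac1J\sum_{j=1}^J\ \sup_{L_j\le N\le L_{j+1}}\|\mathcal E_N\|_{L^1}\ll\exp(-(\log J)^c).
\]
\item[(ii)] If $m=1$ and $g=g_1$, then for all large $N$,
\[
\Big\|\E_{n\sim N}V(g(n))-\frac1N\int_N^{2N}V(g(t))\,dt\Big\|_{L^1}\ll\exp(-(\log N)^c).
\]
This also holds with $V(u)=T^{a_1[u]}h_1\cdots T^{a_k[u]}h_k$ for fixed $a_1,\dots,a_k\in\Z$.
\end{enumerate}
\end{thmB}

Part (i) upgrades the limit formula of \cite{BMR} to almost everywhere convergence. No separation of growth rates is needed.

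\begin{corBone}
Let $f_1,\dots,f_k$ be an independent family with Property (F), and let $W(t)=\log\log t$ for large $t$. For every system and all $h_i\in L^\infty$, the averages \eqref{eq:weighted} converge almost everywhere to $h_1^*\cdots h_k^*$.
\end{corBone}

\begin{corBtwo}
Let $f$ be fractional and eventually positive, and let $a_1,\dots,a_k\in\Z$. For every system, all $h_i\in L^\infty$ and almost every $\omega$,
\[
\lim_{N\to\infty}\frac1N\sum_{n\le N}\prod_{i=1}^kh_i(T^{a_i[f(n)]}\omega)
=\lim_{N\to\infty}\frac1N\sum_{n\le N}\prod_{i=1}^kh_i(T^{a_in}\omega),
\]
in the sense that if either limit exists then so does the other, and they agree. For $k=2$ both limits exist almost everywhere.
\end{corBtwo}

Thus every pointwise theorem for linear iterates and bounded functions carries over to $[f(n)]$. This includes the theorem for mixing systems in the preprint \cite{OAI}.

\subsection{Limitations and a counterexample}

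We do not cover all the families of \cite{BMR}. Property (F) excludes spans that contain a non-zero polynomial or a slowly growing function such as $\log t$. Also, Corollary B1 is proved for the weight $\log\log t$ and not for Ces\`aro averages. This weight comes from the average over $j$ in Theorem B(i), which cannot be removed from that estimate.

\begin{example}\label{ex:scale}
Take $(f_1,f_2,f_3)=(t^{1/3},2t^{1/3},t^{2/3})$ and write $e(x)=e^{2\pi ix}$. Given $N$, let $\alpha=N^{-1/2}$ and let $T(x,y)=(x+\alpha,y+2x+\alpha)$ act on $\R^2/\Z^2$. For $h_1=e(-2y)$, $h_2=e(y)$, $h_3=e(-2x)$ we have
\[
\int e(y+2x)\,T^{n_1}h_1\,T^{n_2}h_2\,T^{n_3}h_3\,d\mu=1_{n_2=2n_1}\,e\big(2\alpha(n_1^2-n_3)\big).
\]
Along $n_i=[f_i(n)]$ with $n\sim N$ this has mean $1/2+o(1)$, because $n_1^2-n_3=O(N^{1/3})$. Its mean over the cube is $o(1)$. Hence $\|\mathcal E_N\|_{L^1}\ge1/2-o(1)$ for this system.
\end{example}

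\subsection{Outline of the paper}

Section \ref{sec:prelim} contains background, and Section \ref{sec:cor} reduces all the results to Theorem B.

In Section \ref{sec:norms} we control the averages by Gowers norms on short intervals. This is a quantitative form of Bergelson's PET induction \cite{Ber}, organised as in \cite[Section 4]{BMR}. The intervals can be much shorter than the iterates, which is the main difficulty. In rank one we overcome it by an induction on scales. Its step adapts the seminorm smoothing argument of Frantzikinakis and Kuca \cite{FK1} and the dual--difference interchange of Peluse and Prendiville \cite{PP}. In general rank we use instead a decomposition, in the spirit of \cite{Gow}, that is stable over most ranges of scales.

Section \ref{sec:main} treats the nilsequences supplied by the inverse theorem of Leng, Sah and Sawhney \cite{LSS1}. It combines Leng's equidistribution theorem \cite{Leng} with Taylor expansion on short intervals as in \cite{Fra}. The results of \cite{LSS1,Leng} were used by Altman and Sawhney \cite{AS} to compare polynomial patterns with linear ones. Section \ref{sec:open} lists open questions.

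\section{Preliminaries}\label{sec:prelim}

Constants may depend on the functions $f_i,g_l$, on the integers $a_i$, and on the steps and degrees that occur, all of which are bounded. We write $\|x\|$ for the distance from a real number $x$ to $\Z$.

\subsection{Preliminaries on nilmanifolds}

We use the terminology of \cite{GT12}. Nilpotent Lie groups are connected and simply connected. A filtered nilmanifold $G/\Gamma$ comes with a Mal'cev basis and the associated right-invariant metric on $G$. The lower central series is $G=G_{(1)}\supset G_{(2)}\supset\cdots$. A horizontal character is a continuous homomorphism $\chi\colon G\to\R$ with $\chi(\Gamma)\subset\Z$; we also regard it as a linear form on the Lie algebra. For $P(n)=\sum_j\alpha_j\binom nj$ we put $\|P\|_{C^\infty[H]}=\max_{j\ge1}H^j\|\alpha_j\|$.

Let $Q\ge2$. A function $F$ on $G/\Gamma$ has \emph{size at most $Q$} if $|F|\le1$, $\dim G\le Q$, and both the Lipschitz constant of $F$ and the heights of the structure constants of the basis are at most $e^Q$. We use the same term for a nilsequence $F(p(n)\Gamma)$, where $p$ is a polynomial sequence. A quantity is \emph{moderate} if it is at most $\exp(Q^{O(1)})$. A group element is moderate if its coordinates are.

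We use the following standard facts freely. See \cite[Appendix A]{GT12}, and \cite[Appendices A and B]{Leng} for the dependence on the dimension.
\begin{itemize}
\item Each element of $G$ is a moderate element times an element of $\Gamma$. Left multiplication by a moderate element has moderate Lipschitz constant.
\item Sizes remain $Q^{O(1)}$ on taking products, on passing to rational subgroups or quotients of moderate height, and on adapting the basis to the lower central series.
\item If $G$ has step at most $s$, then $F$ is uniformly within $e^{-Q}/4$ of a sum of moderately many functions $F_\xi$ of size $Q^{O(1)}$. Here $F_\xi(zx)=e(\xi(z))F_\xi(x)$ for $z\in G_{(s)}$, and the frequencies $\xi$ have moderate height.
\end{itemize}
A map $p\colon\R\to G$ is a \emph{polynomial of degree at most $D$} if $\log p$ is one. It is then a polynomial sequence for the filtration $G_j=G_{(\lceil j/D\rceil)}$, $j\ge1$.

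\begin{theorem}[{\cite[Theorem 1.2]{LSS1}}]\label{thm:LSS}
Let $0<\delta\le1/10$. If $|h|\le1$ and $\|h\|_{U^{s+1}[H]}\ge\delta$, then there is a nilsequence $\Psi$ of degree $s$ and size at most $Q=\log^{O(1)}(1/\delta)$ with $|\E_{n\le H}h(n)\Psi(n)|\ge e^{-Q}$.
\end{theorem}

\begin{theorem}[{\cite{Leng}; see also \cite[Section 5]{LSS1}}]\label{thm:Leng}
Let $G$ have step at most $s$. Let $F$ have size at most $Q$ and a frequency $\xi$ on $G_{(s)}$ of height at most $e^Q$. Let $p$ be a polynomial sequence of bounded degree with $|\E_{n\le H}F(p(n)\Gamma)|\ge e^{-Q}$. Then either $H$ is moderate, or there are horizontal characters $\chi_1,\dots,\chi_r$ of moderate height such that every $\|\chi_i\circ p\|_{C^\infty[H]}$ is moderate and $\xi$ vanishes on all $s$-fold commutators of elements of $\bigcap_i\ker\chi_i$.
\end{theorem}

\subsection{Preliminaries on Hardy fields}

We may assume that $\mathcal H$ contains $\R(t)$ and $\log t$. Put $\deg f=\lim\log|f(t)|/\log t$. By L'H\^opital's rule, $tf'/f\to\deg f$. Moreover $\deg f'\le\deg f-1$, with equality unless $f$ tends to a non-zero constant. In a finite-dimensional subspace of $\mathcal H$, any set of functions of pairwise different growth extends to a basis with the same property. In particular only finitely many degrees occur in such a subspace.

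No derivative of a fractional function $g$ tends to a non-zero constant. Hence, for all $j\ge0$,
\begin{equation}\label{eq:der}
|g^{(j)}(t)|=t^{\deg g-j+o(1)},\qquad g^{(j)}(Nx)/g^{(j)}(N)\to x^{\deg g-j}
\end{equation}
locally uniformly in $x>0$. Also, fractional functions of different growth have $j$-th derivatives of different growth. Van der Corput's derivative test of order $\lfloor\deg g\rfloor+2$ and the Erd\H os--Tur\'an inequality give $\sigma>0$ with
\begin{equation}\label{eq:disc}
\E_{n\sim N}1_{\|g(n+\theta)-y\|\le\eps}\ll\eps+N^{-\sigma}
\end{equation}
uniformly in $y\in\R$, $\theta\in[0,1]$ and $\eps>0$.

\begin{lemma}\label{lem:wronski}
Let $\psi_1,\dots,\psi_r$ be fractional functions of different growth and let $j_0\ge0$. Uniformly for $\psi=\sum_la_l\psi_l$ and $t\asymp N$,
\[
\max_l|a_l|N^{\deg\psi_l}\le N^{o(1)}\max_{j_0\le j<j_0+r}N^j|\psi^{(j)}(t)|.
\]
\end{lemma}

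\begin{proof}
If $u_1\prec\dots\prec u_r$ in $\mathcal H$ have finite degrees, their Wronskian has degree $\sum_l\deg u_l-\binom r2$. This follows by induction from the identity
\[
\operatorname{Wr}(u_1,\dots,u_r)=u_1^r\operatorname{Wr}\big((u_2/u_1)',\dots,(u_r/u_1)'\big),
\]
since $|u_l/u_1|\to\infty$ for $l\ge2$. Take $u_l=\psi_l^{(j_0)}$. The matrix $(t^{j-\deg\psi_l}\psi_l^{(j)}(t))_{j,l}$ then has entries at most $t^{o(1)}$ and determinant of modulus $t^{o(1)}$. Apply Cramer's rule.
\end{proof}

A power of a fractional function can be an integer polynomial, as with $(t^{3/2})^2$. The next lemma shows that a bound on the derivative rules out such resonances.

\begin{lemma}\label{lem:powers}
Let $g$ be fractional of degree $\beta$ and let $D\in\N$. There are $B,D_1$ such that the following holds for each sufficiently small fixed $\eta>0$ and large $N$. Let $I\subset[N,2N]$ be an interval of length $\asymp N^{1-\eta}$, and let $P\in\R[u]$ have degree at most $D$. Suppose that $|P'|\le N^{o(1)}$ on $g(I)$ and that, for some $t_0\asymp N$,
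\[
\|(P\circ g)^{(j)}(t_0)\|\le N^{o(1)}|I|^{-j}\qquad(1\le j\le D_1).
\]
Then $|P'|\le N^{B\eta-\beta}$ on $g([N/2,3N])$.
\end{lemma}

\begin{proof}
The constants in $O(\eta)$ depend only on $g$ and $D$. By interpolation, the coefficient of $u^j$ in $P$ is at most $N^{O(\eta)-(j-1)\beta}$ for $j\ge1$.

Let $d_1=\lceil D\beta\rceil+1$. Extend $1,t,\dots,t^{d_1},g$ to a basis of different growth rates for the space spanned by these functions and $g^2,\dots,g^D$. Each added function is fractional or has degree at most $0$. Accordingly, write
\[
\phi:=P\circ g=\sum_{j\le d_1}b_jt^j+\sum_{l\le r}a_l\psi_l+\phi_0,
\]
where the $\psi_l$ are the fractional basis elements and $\phi_0$ collects the remaining ones. Apart from $b_0$, all coefficients are at most $N^{O(\eta)}$. Hence $|\phi_0^{(j)}|\le N^{O(\eta)-j}$. For $j\ge1$, the number $b_j$ is a fixed linear combination of the coefficients of $u^2,\dots,u^D$ in $P$, so $|b_j|\le N^{O(\eta)-\beta}$.

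Put $D_1=d_1+r$. For $d_1<j\le D_1$ we have $|\phi^{(j)}(t_0)|<1/2$, so the hypothesis gives $|\phi^{(j)}(t_0)|\le N^{O(\eta)-j}$. By Lemma \ref{lem:wronski}, $|a_l|N^{\deg\psi_l}\le N^{O(\eta)}$ for all $l$.

Next we show that $|b_j|\le N^{O(\eta)-j}$ for $j=d_1,\dots,1$ in turn. If this holds for all larger indices, then $\phi^{(j)}(t_0)=j!\,b_j+O(N^{O(\eta)-j})$. This has modulus less than $1/2$, so the hypothesis gives the bound for $b_j$. Therefore $|\phi'|\le N^{O(\eta)-1}$ on $[N/2,3N]$. Divide by $|g'|=N^{\beta-1+o(1)}$.
\end{proof}

\section{Proofs of Theorem A and the corollaries}\label{sec:cor}

In this section we assume Theorem B. We first recall Varnavides's averaging argument.

\begin{lemma}\label{lem:varn}
If $\mu(A)\ge2\rho_{k+1}(S)$ and $R\ge S$, then the numbers $C(u)=\mu(\bigcap_{i=0}^kT^{-iu}A)$ satisfy $\E_{1\le u\le R}C(u)\gg S^{-4}$.
\end{lemma}

\begin{proof}
Fix $v\in\N$. For $\omega$ in a set of measure at least $\mu(A)/2\ge1/S$, the set $\{j\le S:T^{jv}\omega\in A\}$ has density greater than $\rho_{k+1}(S)$, and so contains a progression. Hence $\sum_{j\le S}C(jv)\ge S^{-2}$. Sum over $v\le R/S$, noting that each $u$ has at most $S$ representations as $jv$.
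\end{proof}

\begin{proof}[Proof of Theorem A]
Regard $E$ as a subset $A$ of the rotation on $\Z/2X\Z$. Its measure is $\alpha=|E|/2X$. A configuration in $A$ whose iterates are smaller than $X$ in modulus is a configuration in $E$. In each part we assume that the stated bound fails for a small $c$, and we find a configuration. Let $c_0$ be the constant from Theorem B.

Let $J$ be maximal with $L_{J+1}^d\le\sqrt X$, so that $\log J\sim\log_3X$. By Theorem B(i) there is $N$ with $\log X\le N\le L_{J+1}$ and $\|\mathcal E_N\|_{L^1}\le\exp(-(\log_3X)^{c_0/2})$. Put $R=N^d$. For (i) and (ii) it suffices to show that
\[
\mathcal M=\E_{u\in[0,R]^m}\,\mu\Big(A\cap\bigcap_iT^{-[\lambda_i(u)]}A\Big)
\]
exceeds this error.

(ii) Split $\Z/2X\Z$ into intervals of length about $R/2$, and discard the last $\lceil\alpha R/8\rceil$ elements of $A$ in each. At least half of $A$ remains. Each remaining element is followed within distance $R$ by at least $\alpha R/8$ elements of $A$. So $\mathcal M\gg\alpha^{k+1}$, which is enough.

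(i) Let the coefficients of the $\lambda_i$ be integers of modulus at most $K$. If every coordinate of $u$ is at distance less than $1/(2mK)$ from $\Z$, then $[\lambda_i(u)]=\lambda_i([u_1],\dots,[u_m])$. So it suffices to bound from below the mean, over integer vectors $u$, of the measure of
\[
\bigcap_{|a_1|,\dots,|a_m|\le K}T^{-a_1u_1-\dots-a_mu_m}A.
\]
By \cite{LSS2}, $\rho_{2K+1}(S)\ll\exp(-(\log_2S)^{c_1})$ for some $c_1>0$. By Lemma \ref{lem:varn}, the set $\bigcap_{|a|\le K}T^{-au_1}A$ therefore has measure at least $\alpha_1$ for a proportion at least $\alpha_1$ of the $u_1\le R$, where $1/\alpha_1=\exp_2(\log^{O(1)}(2/\alpha))$. Repeating this for $u_2,\dots,u_m$ gives
\[
1/\mathcal M\le\exp_{m+1}\big(\log^{O(1)}(2/\alpha)\big)\le\exp_{m+1}\big((\log_{m+3}X)^{1/2}\big)=\exp\big((\log_3X)^{o(1)}\big).
\]
The values of $S$ used obey the same bound, so they are smaller than $R$. This proves (i).

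(iii) Let $S=\lfloor\exp((\log X)^c)\rfloor$ and $N_0=X^{1/(2\deg f)}$. Take $g=f$ and $h_i=1_A$. Let $C(u)=\int1_AV(u)\,d\mu$, where $V$ has iterates $[iu]$ or $i[u]$. These agree when $\|u\|<1/(2k)$. By Lemma \ref{lem:varn}, applied to $T$ or $T^{-1}$, the mean of $C$ between $0$ and $f(N_0)$ is $\gg S^{-4}$.

The intervals between $f(N)$ and $f(2N)$, for $N=2^{-j}N_0\ge\sqrt{N_0}$ with $j\ge1$, cover all but a polynomially small part of this range. On one of them the mean is $\gg S^{-4}$. By \eqref{eq:der}, $N^{-1}\int_N^{2N}C(f(t))\,dt\gg S^{-4}$. If $c<c_0$, Theorem B(ii) gives $n\sim N$ with $C(f(n))>0$.
\end{proof}

Corollary A1 is part (iii) with $f(t)=t^\beta-1/2$. For Corollary A2, note that
\[
(t+j)^\beta=\sum_{0\le l<\beta}j^l\binom\beta lt^{\beta-l}+O(t^{-\eps}).
\]
So the family is rational of rank at most $\lceil\beta\rceil$, and part (i) applies.

\begin{proof}[Proof of Corollary B1]
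Each interval $[L_j,L_{j+1}]$ has $dW$-measure $\log2$. By Theorem B(i), the $L^1$ norms of $J^{-1}\int_{L_1}^{L_J}\mathcal E_t\,dW(t)$ are summable over $J=2,4,8,\dots$. Since $\mathcal E_t\ge0$, it follows that $W(N)^{-1}\int_{L_1}^N\mathcal E_t\,dW(t)\to0$ almost everywhere.

The cube average in $\mathcal E_t$ is $\prod_i\E_{u\in[0,t^d]}T^{[u]}h_i$. By Birkhoff's theorem it tends to $\prod_ih_i^*$ almost everywhere. Finally, $\int_{n/2}^nt^{-1}dW(t)\sim w(n)$. So for every bounded sequence $(z_n)$,
\[
\sum_{n\le N}w(n)z_n=\int_{L_1}^N\E_{n\sim t}z_n\,dW(t)+o(W(N)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary B2]
Sum Theorem B(ii) over dyadic ranges. This shows that the averages of $V(f(\cdot))$ over the integers up to $N$ and over the reals up to $N$ differ by $O(\exp(-(\log N)^{c/2}))$ in $L^1$. The bound is summable along $N_j=\exp(\sqrt j)$, and $N_{j+1}/N_j\to1$. So the difference tends to $0$ almost everywhere.

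A bounded function has mean value $z$ if and only if its averages over $[N,(1+\eps)N]$ tend to $z$ for every $\eps>0$. By \eqref{eq:der}, $f'$ is constant on such an interval up to a factor $1+O(\eps)$, and $f((1+\eps)N)/f(N)\to(1+\eps)^{\deg f}$. Substitute $u=f(t)$ and let $\eps\to0$. It follows that $V(f(t))(\omega)$ has mean value $z$ if and only if $V(u)(\omega)$ does. The last assertion now follows from \cite{Bou}.
\end{proof}

\section{Uniformity norms}\label{sec:norms}

By \eqref{eq:disc}, deleting the error terms in \eqref{eq:basis} changes $[f_i(n)]$ only for a polynomially small proportion of $n\sim N$. Factors with equal iterates can be merged, and factors with iterate $0$ can be dropped. So from now on $f_i=\lambda_i(\bg)$, and $f_0:=0,f_1,\dots,f_k$ are distinct. Let $\mathcal V$ be the span of the $g_l$. Let $\mathcal D$ be the set of degrees of its non-zero elements, and put $\beta=\min\mathcal D>0$.

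In this section $n$ ranges over a coset $\Z+\theta$, and all estimates are uniform in $\theta$. We take $N$ large and $\exp(-\sqrt{\log N})\le\delta\le1/10$. A quantity is \emph{large} if it is at least $\delta^{O(1)}$. It is \emph{negligible} if it is at most $\delta^C$, with $C$ as big as the argument requires. Every fixed negative power of $N$ is negligible. Exponents of $\delta$ in a conclusion depend on those in the hypotheses, but the integers $s$ below do not.

We work on a circle $\R/M\Z$ with its probability measure. A function $h$ is \emph{$r$-regular} if $|h|\le1$ and
\[
\|h(\cdot+v)-h\|_{L^1}\le\delta^{-O(1)}N^{-r}|v|\qquad(v\in\R).
\]
This property is preserved by translations, conjugation and products. Put
\[
\Lambda(h_0,\dots,h_k)=\E_{n\sim N}\Big|\int\prod_{i=0}^kh_i(x+f_i(n))\,dx\Big|.
\]
Let $\Delta_wh=h(\cdot+w)\overline h$ and $\Delta_\bw=\Delta_{w_1}\cdots\Delta_{w_s}$. Let $\nu_\ell$ be the uniform measure on $[0,\ell]$, and $\tilde\nu_\ell$ its reflection. For a list $\bl=(\ell_1,\dots,\ell_s)$, the box seminorm is defined by
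\[
\|h\|_{\bl}^{2^s}=\E_\bw\int\Delta_\bw h,
\]
where the $w_j$ are independent with laws $\nu_{\ell_j}*\tilde\nu_{\ell_j}$. It is translation invariant and symmetric in the $\ell_j$, and
\begin{equation}\label{eq:box}
\|h\|_{\bl,\ell}^{2^{s+1}}=\E_\bw\|\Delta_\bw h*\nu_\ell\|_{L^2}^2\ge\E_\bw\Big|\int\Delta_\bw h\Big|^2.
\end{equation}
We write $\ell^{[s]}$ for $\ell$ repeated $s$ times. Thus $\|\cdot\|_{M^{[s]}}$ is the Gowers norm of the circle.

We use van der Corput's inequality in the following form. If $G$ and the $G_n$ are bounded by $1$, and $v$ is the difference of two independent uniform elements of $\{1,\dots,H\}$, then
\begin{equation}\label{eq:vdc}
\Big(\E_{n\in I}\Big|\int G\,G_n\Big|\Big)^2\le\E_v\E_{n\in I}\Big|\int G_{n+v}\overline{G_n}\Big|+O(H/|I|).
\end{equation}

\subsection{The almost linear case}

\begin{lemma}\label{lem:linear}
Let $q_1,\dots,q_R$ be $C^1$ functions on an interval $I$, let $\sigma_1,\dots,\sigma_R\ne0$, and let $\ell\ge N^r$. Suppose that, for each $a$, the three quantities
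\[
|\sigma_a|N^{-r},\qquad \frac{\ell}{|\sigma_a||I|},\qquad \ell N^{-r}\sup_I|q_a'/\sigma_a-1|
\]
are negligible. If $h,h_1,\dots,h_R$ are $r$-regular and $\E_{n\in I}|\int h(x)\prod_ah_a(x+q_a(n))\,dx|$ is large, then so is $\E_\bw|\int\Delta_\bw h|$. Here $w_1,\dots,w_R$ are independent with law $\nu_\ell*\tilde\nu_\ell$.
\end{lemma}

\begin{proof}
Order the indices so that $|\sigma_1|\ge\dots\ge|\sigma_R|$. Translate $x$ by $-q_1(n)$, and apply \eqref{eq:vdc} with $G=h_1$ and $H=\lfloor\ell/|\sigma_1|\rfloor$. For $|v|\le H$ and $n,n+v\in I$, the difference $q_a(n+v)-q_a(n)$ equals $v\sigma_a$ up to a negligible multiple of $N^r$. By regularity we may ignore this error.

Translating back, we obtain for each $v$ an average of the original form without $h_1$. In it $h$ is replaced by $\Delta_{-v\sigma_1}h$, and $h_a$ by $\Delta_{v(\sigma_a-\sigma_1)}h_a$. The mean of these averages over $v$ is large. Remove the indices $2,\dots,R$ in the same way. At the end, each variable $-v\sigma_a$ can be coupled to within $O(|\sigma_a|)$ with a variable of law $\nu_\ell*\tilde\nu_\ell$. This changes the average negligibly.
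\end{proof}

\subsection{Control on short intervals}

\begin{proposition}\label{prop:local}
There is $0<\gamma<\min(\beta,1/2)$ such that for each $r\in[0,\beta-\gamma]$ there is $s$ with the following property. If $h_0,\dots,h_k$ are $r$-regular and $\Lambda(h_0,\dots,h_k)$ is large, then every $\|h_i\|_{\ell^{[s]}}$ is large, where $\ell=\lfloor N^{r+\gamma/4}\rfloor$.
\end{proposition}

\begin{proof}
Choose $\eta\in[1/4,1/2]$ such that
\begin{equation}\label{eq:gap}
|b-j\eta-r|\ge\gamma\qquad(b\in\mathcal D,\ j\ge0).
\end{equation}
This is automatic for $j=0$ and for $j>4\max\mathcal D+2$. Each other pair $(b,j)$ excludes a set of $\eta$ of measure at most $2\gamma$. So the choice is possible if $\gamma$ is small in terms of $\mathcal D$ alone.

\emph{Positions.} A \emph{position} $q(t,\bv)$ is an integer combination of functions $f_i(t+v)$, where each $v$ is a sum of some of the variables $v_1,v_2,\dots$. Its formal Taylor series in $\bv$ is $\sum_\alpha\bv^\alpha\psi_\alpha^{(|\alpha|)}(t)$, with uniquely determined $\psi_\alpha\in\mathcal V$. Define
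\[
\ex(q)=\max_\alpha(\deg\psi_\alpha-\eta|\alpha|),
\]
and let the \emph{order} of $q$ be $\max(0,\lceil(\ex(q)-r)/\eta\rceil)$. Clearly $\ex(q\pm\tilde q)\le\max(\ex(q),\ex(\tilde q))$. If $v$ is a new variable, then
\begin{equation}\label{eq:ex}
\ex\big(q(t+v)-q(t)\big)=\ex(q)-\eta,\qquad \ex\big(q(t+v)-\tilde q(t)\big)\ge\ex(q-\tilde q).
\end{equation}
For $t\asymp N$ and $|\bv|\ll N^{1-\eta}$, Taylor's theorem and \eqref{eq:der} give
\begin{equation}\label{eq:upper}
|\partial_t^jq|\le N^{\max(\ex(q),-1)-j+o(1)}\qquad(j=0,1,2).
\end{equation}
By \eqref{eq:gap}, a position of order $0$ is therefore a negligible multiple of $N^r$.

\emph{The PET step.} A \emph{stage} is a finite list of positions $q_a$, each carrying a function $\tilde h_a$ equal to some $h_i$ or $\overline{h_i}$. One position $q_*$ is marked. We require that $q_a-q_*$ has positive order for every unmarked $a$, and that
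\[
\E_\bv\E_{n\sim N}\Big|\int\prod_a\tilde h_a(x+q_a(n,\bv))\,dx\Big|
\]
is large. Here the $v_j$ are independent and distributed as in \eqref{eq:vdc}, with $H=\lfloor N^{1-\eta}\rfloor$. The list $f_0,\dots,f_k$, with $f_i$ marked, is a stage.

Let $D$ be the largest order of a difference $q_a-q_*$, and suppose $D\ge2$. Choose $q_b$ with $q_b-q_*$ of order $D$, and subtract it from all positions. Now $q_*$ has order $D$, and all orders are at most $D$. Replace the positions of order $0$ by $0$, at negligible cost, and apply \eqref{eq:vdc}. This deletes those positions and replaces every other $q(t)$ by the pair $q(t),q(t+v)$. Keep the mark on $q_*(t)$. By \eqref{eq:ex} the result is a stage.

\emph{Termination.} Call two positions of order $j\ge1$ equivalent if their difference has smaller order, and let $c_j$ be the number of classes of order $j$. Deleting and doubling as above does not change $(c_D,\dots,c_1)$.

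Suppose $D$ has not decreased. Let $j$ be the least order in the new list. We can choose the next $q_b$ of order $j$: any such position will do if $j<D$, and if $j=D$ we take one that is not equivalent to $q_*$. Subtracting it preserves $c_D,\dots,c_{j+1}$ and lowers $c_j$ by one. So the vector decreases lexicographically. After finitely many steps, which do not depend on $N$ or on the $h_i$, we reach $D=1$.

\emph{The last stage.} Subtract $q_*$ from all positions. Each unmarked position then has exponent $e_a\in[r+\gamma,r+\eta]$. Split $(N,2N]$ into intervals $I$ of length $\asymp N^{1-\gamma/2}$, with left endpoints $t_I$.

Up to $O(N^{-2})$, the number $\sigma_a=\partial_tq_a(t_I,\bv)$ is a polynomial of bounded degree in $\bv/N^{1-\eta}$. One of its coefficients has modulus $N^{e_a-1+o(1)}$. By the sublevel set estimate for polynomials, $|\sigma_a|\ge N^{e_a-1-\gamma/10}$ outside a polynomially small proportion of $\bv$. So we can fix $I$ and $\bv$ such that these bounds hold and the average over $n\in I$ is large.

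By \eqref{eq:upper}, the three quantities in Lemma \ref{lem:linear} are at most $N^{-1/2+o(1)}$, $N^{-3\gamma/20+o(1)}$ and $N^{-3\gamma/20+o(1)}$. That lemma and \eqref{eq:box} finish the proof.
\end{proof}

\subsection{Global control in rank one}

\begin{proposition}\label{prop:global}
Let $f_i=\alpha_ig$ and $M\asymp|g(N)|$. There is $s$ such that, if $h_0,\dots,h_k$ are $0$-regular and $\Lambda(h_0,\dots,h_k)$ is large, then every $\|h_i\|_{M^{[s]}}$ is large.
\end{proposition}

\begin{proof}
Let $r\ge0$ be a multiple of $\gamma/4$, put $r'=r+\gamma/4$, and let $B\subset\{0,\dots,k\}$. A tuple has \emph{type $(r,B)$} if $h_i$ is $r$-regular for $i\in B$ and $r'$-regular for $i\notin B$. For a given type, say that $\bl$ \emph{controls $i$} if $\|h_i\|_{\bl}$ is large whenever $\Lambda$ is large.

We show that for each type some $M^{[s]}$ controls all indices. The proof is by downward induction on $r$ and upward induction on $|B|$. Note that type $(r,\emptyset)$ is the same as type $(r',\{0,\dots,k\})$.

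\emph{The base case.} Let $r$ be the least multiple of $\gamma/4$ above $\beta-\gamma$. The function
\[
C(u)=\Big|\int\prod_ih_i(x+\alpha_iu)\,dx\Big|
\]
has Lipschitz constant $\delta^{-O(1)}N^{-r}$. The gaps $|g(n+1)-g(n)|$ are comparable to $M/N$. Both $M/N$ and $1$ are negligible multiples of $N^r$. So $C$ has large mean over the integers between $g(N)$ and $g(2N)$.

Apply Lemma \ref{lem:linear} with the linear functions $(\alpha_a-\alpha_i)u$, $a\ne i$, and with $\ell=\delta^{C_1}M$ for a big constant $C_1$. The density of $\nu_\ell*\tilde\nu_\ell$ on the circle is at most $\delta^{-O(1)}$. Hence $|\int\Delta_\bw h_i|$ also has large mean for uniformly distributed $\bw$. By \eqref{eq:box}, $M^{[k+1]}$ controls $i$.

From now on $r\le\beta-\gamma$ and $\ell=\lfloor N^{r'}\rfloor$.

\emph{The case $B=\{b\}$.} For each $n$, the product of the factors other than $h_b$ is $r'$-regular. So $\Lambda$ stays large when $h_b$ is replaced by $h_b*\nu_{\delta^{C_1}\ell}$. The new tuple has type $(r,\emptyset)$. Convolution does not increase the seminorms, so the induction hypothesis applies.

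\emph{The case $|B|\ge2$.} Let $s$ work for all the types $(r,B\setminus\{b\})$ with $b\in B$. We claim that, for type $(r,B)$,
\begin{equation}\label{eq:claim}
\text{if $(\bl,\ell)$ controls $b\in B$, then $(\bl,M^{[s]})$ controls every $i\ne b$.}
\end{equation}
By Proposition \ref{prop:local}, some $\ell^{[S]}$ controls all indices. Apply \eqref{eq:claim} with two different elements of $B$. This shows that $(\ell^{[S-1]},M^{[s]})$ controls all indices. After $S$ such steps $M^{[Ss]}$ does, as required.

To prove the claim, suppose that $\Lambda$ is large. Write $\Lambda=\int h_bD$, where
\[
D(y)=\E_n\,z_n\prod_{i\ne b}h_i(y+f_i(n)-f_b(n)),\qquad|z_n|=1.
\]
Let $\nu=\nu_{\delta^{C_1}N^r}$. Since $h_b$ is $r$-regular, $\|D*\nu\|_{L^2}$ is large. The function $F=D*\nu*\tilde\nu$ is $r$-regular, and $\int\overline FD=\|D*\nu\|_{L^2}^2$. So $\Lambda$ is still large with $\overline F$ in place of $h_b$. By hypothesis, $\|F\|_{\bl,\ell}$ is large. By \eqref{eq:box}, this says that
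\[
\E_\bw\int\Delta_\bw F\cdot U_\bw\quad\text{is large, where }U_\bw=\overline{\Delta_\bw F}*\nu_\ell*\tilde\nu_\ell .
\]
Each $U_\bw$ is $r'$-regular.

Let $\bw=(w_1,\dots,w_p)$ and $\Sigma\bw=w_1+\dots+w_p$. Every factor of $\Delta_\bw F(y)$ other than $F(y+\Sigma\bw)$ omits some variable $w_j$. Expand that one factor as $F=\E_{n,v}F_{n,v}$, where $v$ has law $\nu*\tilde\nu$ and
\[
F_{n,v}(y)=z_n\prod_{i\ne b}h_i(y+v+f_i(n)-f_b(n)).
\]
For fixed $y,n,v$, apply the Cauchy--Schwarz inequality once in each $w_j$. This removes the other factors and shows that
\[
\E_{\bw^0,\bw^1}\E_{n,v}\int\prod_{\iota\in\{0,1\}^p}\mathcal C^{|\iota|}\big(F_{n,v}(y+\Sigma\bw^\iota)\,U_{\bw^\iota}(y)\big)\,dy
\]
is large. Here $\mathcal C$ is conjugation, $\bw^0,\bw^1$ are independent copies of $\bw$, and $\bw^\iota=(w_j^{\iota_j})_j$.

For fixed $\bw^0,\bw^1,v$, the average over $n$ is at most $\Lambda(h_0',\dots,h_k')$ in modulus. Here $h_b'=\prod_\iota\mathcal C^{|\iota|}U_{\bw^\iota}$, and for $i\ne b$ the function $h_i'$ is a translate of $\Delta_{\bw^0-\bw^1}h_i$. This tuple has type $(r,B\setminus\{b\})$. By induction,
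\[
\E_{\bw^0,\bw^1}\|\Delta_{\bw^0-\bw^1}h_i\|_{M^{[s]}}^{2^s}
\]
is large. Finally, replacing $w_j^0-w_j^1$ by $w_j$ does not decrease this average. Indeed, by the identity in \eqref{eq:box} applied to the $j$-th variable, it removes one convolution from inside an $L^2$ norm. Doing this for every $j$ proves \eqref{eq:claim}.
\end{proof}

\subsection{Correlation with nilsequences}

Given $s$ and $Q$, let $\mathcal N_Q$ be the set of real-valued nilsequences of degree at most $s$ and size at most $Q$. For $h\colon\Z/M\Z\to\mathbb C$ and $L$ dividing $M$, put
\[
\|h\|_{Q,L}=\E_I\sup_{\Psi\in\mathcal N_Q}|\E_{x\in I}h(x)\Psi(x)|,
\]
where $I$ runs over the intervals $[aL,(a+1)L)\subset[0,M)$. If $L$ divides $L'$, then $\|h\|_{Q,L'}\le\|h\|_{Q,L}$.

\begin{corollary}\label{cor:inverse}
There are $s$, $\kappa>0$ and $C$ with the following property. Let $\delta\le1/10$, $Q=\log^C(1/\delta)$ and $\log N\ge Q^2$. Let $m_i(n)=f_i(n)+v_i+O(1)$ be integers, where the $v_i$ are arbitrary real constants. Suppose that $h_0,\dots,h_k$ are functions on $\Z/M\Z$, bounded by $1$, with
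\[
\E_{n\sim N}\Big|\E_xh_0(x)\prod_{i=1}^kh_i(x+m_i(n))\Big|\ge\delta.
\]
Then for each $i\ge1$:
\begin{enumerate}
\item[(a)] if $M\ge N$, then $\|h_i\|_{Q,L}>e^{-Q}$ for every divisor $L\le N^\kappa$ of $M$;
\item[(b)] if the rank is $1$ and $M\asymp|g(N)|$, then $\|h_i\|_{Q,M}>e^{-Q}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $\tilde h_i(y)=h_i(\lfloor y\rfloor)$ for $i\ge1$, and $\tilde h_0(y)=h_0(\lfloor y\rfloor)1_{\{y\}<1/2}$. These functions are $0$-regular. Choose bounded $e_i(n)\in\frac12\Z$ with $f_i(n)+v_i+e_i(n)-m_i(n)\in[0,1/2)$. Then the average over $x$ equals
\[
2\int\tilde h_0(y)\prod_{i\ge1}\tilde h_i(y+f_i(n)+v_i+e_i(n))\,dy.
\]
The $e_i(n)$ take boundedly many values, so $\Lambda$ is large for some translates of the $\tilde h_i$.

(a) By Proposition \ref{prop:local} with $r=0$, the seminorm $\|\tilde h_i\|_{\ell^{[s]}}$ is large for $\ell=\lfloor N^{\gamma/4}\rfloor$ and some $s\ge2$. So, for a large set of $y$, the function $\bw\mapsto\tilde h_i(y+\Sigma\bw)$ on $[0,\ell]^s$ has large correlation with a product of bounded functions that each omit one variable. Fix the fractional parts of the $w_j$ and apply the Cauchy--Schwarz inequality. We find that $h_i$ has large $U^s$ norm on $[a,a+s\ell)$ for a large proportion of $a$.

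Apply Theorem \ref{thm:LSS} on each such interval, and take real or imaginary parts. If $L\le N^{\gamma/8}$, the interval is a union of intervals of the partition, up to a polynomially small remainder. Averaging over $a$ gives (a).

(b) By Proposition \ref{prop:global}, $\|\tilde h_i\|_{M^{[s]}}$ is large. Fixing fractional parts and using the Gowers--Cauchy--Schwarz inequality gives
\[
\|\tilde h_i\|_{M^{[s]}}\le\|h_i\|_{U^s(\Z/M\Z)}\ll\|h_i\|_{U^s[M]}.
\]
Apply Theorem \ref{thm:LSS}.
\end{proof}

\section{Proof of Theorem B}\label{sec:main}

\subsection{From nilsequences to flows of moderate speed}

The following is a quantitative form of a known lifting construction; compare \cite[Appendix C]{GTZ}. The important feature for us is the bound on $Y$.

\begin{lemma}\label{lem:flow}
Let $\Psi$ be a nilsequence of bounded degree and size at most $Q$. There are a nilmanifold $\tilde G/\tilde\Gamma$ of bounded step, a function $\tilde F$ of size $Q^{O(1)}$ and a moderate element $Y$ of the Lie algebra such that
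\[
\Psi([y])=\tilde F(\exp(yY)\tilde\Gamma)\qquad\text{whenever }\|y-1/2\|\ge e^{-Q}.
\]
\end{lemma}

\begin{proof}
Write $\Psi(n)=F(p(n)\Gamma)$. Let $X_i$ be the Mal'cev basis, and let $d_i$ be the degree of $X_i$ in the filtration. By \cite[Section 6]{GT12}, the polynomial sequences are the maps $u\mapsto\prod_i\exp(P_i(u)X_i)$ with $P_i\in\R[u]$ and $\deg P_i\le d_i$. They form a group $\mathcal P$. Those with all $P_i$ integer-valued form a lattice $\mathcal P_\Gamma$, with Mal'cev basis $\binom ujX_i$, $j\le d_i$.

Let $\tilde G=\mathcal P\rtimes\{S^y:y\in\R\}$, where $S^yqS^{-y}=q(\cdot+y)$, and let $\tilde\Gamma=\mathcal P_\Gamma\rtimes S^\Z$. This group has bounded step, dimension $O(Q)$ and structure constants of moderate height.

Let $\varphi\colon[-\frac12,\frac12]\to[0,1]$ be $e^Q$-Lipschitz, vanish at $\pm\frac12$, and equal $1$ at distance at least $e^{-Q}$ from these points. Define
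\[
F_1(S^\tau q\tilde\Gamma)=\varphi(\tau)F(q(0)\Gamma)\qquad(|\tau|\le1/2,\ q\in\mathcal P).
\]
This function has size $Q^{O(1)}$. Since $S^yp\tilde\Gamma=S^{y-[y]}p(\cdot+[y])\tilde\Gamma$, we have $F_1(S^yp\tilde\Gamma)=\varphi(y-[y])\Psi([y])$. Write $p\tilde\Gamma=p_0\tilde\Gamma$ with $p_0$ moderate. Take $\tilde F=F_1(p_0\,\cdot)$ and $\exp(yY)=p_0^{-1}S^yp_0$.
\end{proof}

\subsection{Lowering the step}

Let $G$ have step at most $s$, let $F$ have size at most $Q$, and let $p$ be a polynomial of bounded degree. Put $K_*=\exp(Q^C)$, with $C$ sufficiently big in terms of $s$ and that degree. An \emph{obstruction} for $p$ on $\{1,\dots,H\}$ is a horizontal character $\chi$ of height at most $K_*$ with $\|\chi\circ p\|_{C^\infty[H]}\le K_*$. For a bounded integer $q\ge1$, every obstruction satisfies
\begin{equation}\label{eq:obstruction}
\|q\,(\chi\circ p)^{(j)}(0)\|\ll K_*H^{-j}\qquad(j\ge1).
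\end{equation}

\begin{lemma}\label{lem:step}
Let $H\ge K_*$. Let $G'$ be the common kernel of a set of horizontal characters of height at most $K_*$ that contains all the obstructions. Let $F'$ be the average of $F$ over the central torus $G'_{(s)}/(G'_{(s)}\cap\Gamma)$. Then
\[
|\E_{n\le H}(F-F')(p(n)\Gamma)|\le e^{-Q}.
\]
\end{lemma}

\begin{proof}
Approximate $F$ by a sum of functions $F_\xi$. The averaging annihilates those with $\xi$ non-trivial on $G'_{(s)}$ and fixes the others. If the bound fails, one of the former has an average whose reciprocal is moderate. Theorem \ref{thm:Leng} then gives obstructions such that $\xi$ vanishes on the $s$-fold commutators of their common kernel. That kernel contains $G'$, so $\xi$ is trivial on $G'_{(s)}$. This is a contradiction.
\end{proof}

For moderate $p_0\in G$, the function $x\mapsto F'(p_0x\Gamma)$ on $G'$ descends to a function of size $Q^{O(1)}$ on a nilmanifold of the group $G'/G'_{(s)}$. This group has step at most $s-1$. The next two propositions follow by induction on the step, and both are trivial for step $0$.

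\subsection{Proof of part (i)}

\begin{proposition}\label{prop:most}
Let $G$ have bounded step, let $F$ have size at most $Q$, and let $Y_1,\dots,Y_m$ have norm at most $e^Q$. Put $\Phi(u)=F(\exp(\sum_lu_lY_l)\Gamma)$. For all but $Q^{O(1)}$ values of $j\in\N$,
\[
\E_{n\sim N}\Phi(\bg(n)+u)=\E_{n\sim N}\Phi(\bg(n))+O(e^{-Q})
\]
for all $N\in[L_j,L_{j+1}]$ and $u\in[0,N^d]^m$.
\end{proposition}

\begin{proof}
After discarding $O(\log Q)$ values of $j$, we may assume that all moderate quantities are at most $\exp(\sqrt{\log N})$. Let $\mathcal X_j$ be the set of horizontal characters of height at most $K_*$ with $|\chi(Y_l)|\le1/L_j$ for all $l$. Their common kernels increase with $j$. So $\N$ splits into at most $Q+1$ intervals on which the kernel is constant.

Let $[a,b]$ be one of these intervals, and let $G'$ be its kernel. By Cramer's rule, there are $Y_l'$ in the Lie algebra of $G'$ with $L_b|Y_l-Y_l'|$ moderate. If $b=\infty$ we take $Y_l'=Y_l$. Consider $j\in[a+C_1,b-C_1]$, where $C_1$ is a big constant.

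Put $\eta=\beta/(4(d+m))$, and split $(N,2N]$ into intervals of length $H\asymp N^{1-\eta}$. On each, replace $\bg$ by its Taylor polynomial at the initial point $t_0$. We take the degree bounded but sufficiently high. Since $\Phi$ is $N^{O(1)}$-Lipschitz on the relevant range, the error is $O(1/N)$.

Let $\chi$ be an obstruction for the resulting polynomial sequence, and put $\psi=q\sum_l\chi(Y_l)g_l$. For $d\le i<d+m$ we have $|\psi^{(i)}(t_0)|<1/2$. So \eqref{eq:obstruction} gives $|\psi^{(i)}(t_0)|\le N^{o(1)}H^{-i}$. Apply Lemma \ref{lem:wronski} in a basis of $\mathcal V$ of different growth rates. It yields $|\chi(Y_l)|\le N^{-\beta/2}\le1/L_a$ for all $l$. Thus $\chi\in\mathcal X_a$.

By Lemma \ref{lem:step} we may replace $F$ by $F'$ in both averages. We may then replace $Y_l$ by $Y_l'$, with error $N^{O(1)}/L_b\le1/N$. Now apply the induction hypothesis in $G'/G'_{(s)}$. The data there depend only on $[a,b]$. So each of the intervals contributes $Q^{O(1)}$ exceptional values of $j$.
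\end{proof}

The next lemma relates structure on short intervals to structure on long ones. We take $M=L_{J'}$ with $J'$ arbitrarily large.

\begin{lemma}\label{lem:regularity}
Let $h\colon\Z/M\Z\to[-1,1]$, $K=e^{Q_0}$ and $0<\eps<1$. There are functions $\phi_j\colon\Z/M\Z\to[-1,1]$, $j\le J'$, such that:
\begin{enumerate}
\item[(a)] $\|h-\phi_j\|_{Q_0,L_j}\le1/K$;
\item[(b)] $\sum_i\|\phi_{j_i}-\phi_{j_{i+1}}\|_{L^2}^2\le1$ whenever $j_1<j_2<\cdots$;
\item[(c)] $\phi_j$ is within $\eps$ in $L^2$ of a function that, on each interval $[aL_j,(a+1)L_j)$, is a nilsequence of degree at most $s$ and size $(K/\eps)^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi_j$ minimise
\[
\mathcal F_j(\phi)=\|\phi\|_{L^2}^2+K\|h-\phi\|_{Q_0,L_j}
\]
over functions with values in $[-1,1]$. The minimum is at most $\mathcal F_j(h)\le1$, which gives (a). For $i<j$ we have $\mathcal F_j\le\mathcal F_i$. By strong convexity,
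\[
\mathcal F_j(\phi_j)+\|\phi_i-\phi_j\|_{L^2}^2\le\mathcal F_j(\phi_i)\le\mathcal F_i(\phi_i).
\]
Summing these inequalities gives (b).

We have $\|\cdot\|_{Q_0,L_j}=\max_\Psi\langle\cdot,\Psi\rangle$, where $\Psi$ runs over the functions that lie in the closed convex hull of $\mathcal N_{Q_0}$ on each interval. By the minimax theorem, $\phi_j$ minimises $\|\phi\|_{L^2}^2-K\langle\phi,\Psi\rangle$ for one such $\Psi$. So $\phi_j$ is the truncation of $K\Psi/2$ to $[-1,1]$. By random sampling, on each interval $\Psi$ is within $\eps/K$ in mean square of an average of $O(K^2/\eps^2)$ members of $\mathcal N_{Q_0}$. Truncation is $1$-Lipschitz, so (c) follows by passing to the product nilmanifold.
\end{proof}

\begin{proof}[Proof of Theorem B(i)]
By multilinearity we may assume that the $h_i$ are real. It suffices to treat the rotation on $\Z/M\Z$. Indeed, for a general system we apply that case to the functions $x\mapsto h_i(T^x\omega)$ on $[0,M)$, integrate over $\omega$, and let $M\to\infty$. Put
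\[
A_{N,u}(x)=\E_{n\sim N}\prod_ih_i\big(x+[\lambda_i(\bg(n)+u)]\big).
\]
Its mean over $u\in[0,N^d]^m$ is the cube average of $V$, up to $O(1/N)$. So it is enough to estimate
\[
\mathcal D_j=\sup_{L_j\le N\le L_{j+1}}\ \sup_{u\in[0,N^d]^m}\|A_{N,u}-A_{N,0}\|_{L^1}.
\]

Let $\eps\le1/10$, and let $Q_0=\log^C(1/\eps)$ be as in Corollary \ref{cor:inverse}. Apply Lemma \ref{lem:regularity} to each $h_i$ to obtain functions $\phi_{i,j}$. Let $P$ be an integer to be chosen. Split the range of $j$ into runs $[a,a+P]$, where $a$ is a multiple of $P$. By (b), all but $k/\eps^2$ runs satisfy
\[
\|\phi_{i,a}-\phi_{i,a+P}\|_{L^2}\le\eps\qquad\text{for all }i.
\]
Fix such a run with $a\ge P$, and let $j\in[a+C_1,a+P-C_1]$. For $N\in[L_j,L_{j+1}]$ we then have $L_a\le N^\kappa$ and $N^{d+2}\le L_{a+P}$.

By (a) and Corollary \ref{cor:inverse}(a), replacing each $h_i$ by $\phi_{i,a}$ changes $A_{N,u}$ by $O(\eps)$ in $L^1$. At the same cost we replace $\phi_{i,a}$ by the approximant $\psi_i$ to $\phi_{i,a+P}$ given by (c).

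For all but $O(1/N)$ of the points $x$, all arguments in $A_{N,u}(x)$ lie in the interval of length $L_{a+P}$ that contains $x$. On that interval each $\psi_i(x+\cdot)$ is a nilsequence, which does not depend on $j$. Apply Lemma \ref{lem:flow} to each of them and take the product. We obtain a function $\Phi_x$ as in Proposition \ref{prop:most}, with $Q=(e^{Q_0}/\eps)^{O(1)}$, such that
\[
\prod_i\psi_i(x+[\lambda_i(u)])=\Phi_x(u)
\]
on the relevant range, unless some $\lambda_i(u)$ is within $\eps$ of $\frac12+\Z$. By \eqref{eq:disc}, the exceptions contribute $O(\eps)$.

By Proposition \ref{prop:most}, for each $x$ there are at most $R=Q^{O(1)}$ exceptional values of $j$. Averaging over $x$, we see that the sum of $\mathcal D_j$ over the run is $O(\eps P+R)$. Take $P=\lceil R/\eps\rceil$. Then $N\ge L_P$ is big enough for all the steps above. Bounding the remaining runs trivially gives
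\[
\frac1J\sum_{j\le J}\mathcal D_j\ll\eps+\frac{P}{\eps^2J},\qquad P\le\exp\big(\log^{O(1)}(1/\eps)\big).
\]
It remains to choose $\eps=\exp(-(\log J)^c)$ with $c$ small.
\end{proof}

\subsection{Proof of part (ii)}

Here $g$ is fractional of degree $\beta$.

\begin{proposition}\label{prop:all}
Fix $s$ and $D$. For each sufficiently small $\eta>0$ there is $C_2$ such that the following holds when $\log N\ge Q^{C_2}$. Let $I\subset[N,2N]$ be an interval of length $\asymp N^{1-\eta}$, and let $U$ be the $1$-neighbourhood of $g(I)$. Let $G$ have step at most $s$, and let $F$ have size at most $Q$. Let $p\colon\R\to G$ be a polynomial of degree at most $D$ that is $e^Q$-Lipschitz on $U$. Then the averages
\[
\E_{n\in I\cap(\Z+\theta)}F(p(g(n))\Gamma),\qquad\theta\in[0,1],
\]
differ from one another by $O(e^{-Q})$.
\end{proposition}

\begin{proof}
Let $B,D_1$ be as in Lemma \ref{lem:powers}; they do not depend on $\eta$. We take $C_2$ so big that moderate quantities are at most $\exp(\sqrt{\log N})$. Let $\mathcal X$ be the set of horizontal characters of height at most $K_*$ such that $|(\chi\circ p)'|\le N^{B\eta-\beta}$ on $U$. Let $G'$ be their common kernel. It does not depend on $\theta$.

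For each $\theta$, replace $g$ on $I\cap(\Z+\theta)$ by a Taylor polynomial of bounded degree at least $D_1$, with error $O(1/N)$. Let $\chi$ be an obstruction for the resulting polynomial sequence. By the Lipschitz assumption and \eqref{eq:obstruction}, the polynomial $P=q\,\chi\circ p$ satisfies the hypotheses of Lemma \ref{lem:powers}. So $\chi\in\mathcal X$. By Lemma \ref{lem:step} we may replace $F$ by $F'$, for every $\theta$.

Choose a basis $\chi_1,\dots,\chi_r\in\mathcal X$ for the span of $\mathcal X$. Choose moderate elements $Z_1,\dots,Z_r$ of the Lie algebra with $\chi_i(Z_j)=1_{i=j}$. Split $I$ into intervals $I'$ of length $\asymp N^{1-(B+1)\eta}$. Fix one of them and a point $u_0\in g(I')$. Write $p(u_0)=p_0\gamma_0$ with $p_0$ moderate and $\gamma_0\in\Gamma$. Define
\[
\zeta(u)=\exp\Big(\sum_i\big(\chi_i(p(u))-\chi_i(p(u_0))\big)Z_i\Big),\qquad
p_1(u)=p_0^{-1}\zeta(u)^{-1}p(u)\gamma_0^{-1}.
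\]
Every $\chi_i$ vanishes on $p_1(u)$, so $p_1$ takes values in $G'$. It is a polynomial whose degree is bounded in terms of $s$ and $D$.

On the $1$-neighbourhood of $g(I')$, the element $\zeta(u)$ is within $N^{-\eta+o(1)}$ of the identity. There $p_1$ has moderate Lipschitz constant, because the metric is right-invariant and $p_0,\zeta(u)$ are moderate. Moreover,
\[
F'(p(u)\Gamma)=F'(p_0p_1(u)\Gamma)+O(N^{-\eta/2}).
\]
Apply the induction hypothesis on each $I'$, in the group $G'/G'_{(s)}$, with $(B+1)\eta$ in place of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem B(ii)]
Let $m_i(u)$ denote the iterate $[\lambda_i(u)]$ or $a_i[u]$. In both cases $m_i(u)=\alpha_iu+O(1)$, and we may assume that the $\alpha_i$ are distinct and non-zero.

Let $\E^\theta$ denote the average over $n\in(N,2N]\cap(\Z+\theta)$. Up to $O(1/N)$, the integral in the theorem is the mean over $\theta\in[0,1]$ of $\E^\theta V(g(n))$. So it suffices to rule out that, for some $\theta$,
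\[
\|(\E^0-\E^\theta)V(g(n))\|_{L^1}\ge\delta:=\exp(-(\log N)^c).
\]

Suppose this inequality holds. Take $M=\lceil C_3|g(N)|\rceil$ with $C_3$ big. Passing to a suitable orbit, we obtain functions $h_0,\dots,h_k$ on $[0,M)$, bounded by $1$, such that
\[
\mathcal T(h_1,\dots,h_k):=(\E^0-\E^\theta)\,\E_xh_0(x)\prod_{i=1}^kh_i\big(x+m_i(g(n))\big)
\]
has modulus $\gg\delta$. Here $h_0$ is supported in the middle third of $[0,M)$, so all arguments stay in $[0,M)$.

Write $\mathcal T=\E_xh_1(x)D(x)$, where $|D|\le2$. By the Cauchy--Schwarz inequality,
\[
\mathcal T(\overline D/2,h_2,\dots,h_k)=\tfrac12\|D\|_{L^2}^2\gg\delta^2.
\]
So Corollary \ref{cor:inverse}(b) applies to $\overline D/2$ on one of the two cosets. It gives a nilsequence $\Psi_1$ of size at most $Q_1=\log^{O(1)}(1/\delta)$ with $|\mathcal T(\Psi_1,h_2,\dots,h_k)|\ge e^{-Q_1}$.

Repeat this for $h_2,\dots,h_k$, and then fix $x$. We obtain nilsequences $\Psi_i$ of size at most $Q_k=(\log N)^{O(c)}$ such that
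\[
\Big|(\E^0-\E^\theta)\prod_i\Psi_i\big(x+m_i(g(n))\big)\Big|\ge e^{-Q_k}.
\]
For small $c$, the condition on $N$ in Corollary \ref{cor:inverse} holds at every step.

Apply Lemma \ref{lem:flow}, with parameter $2Q_k$, to $\Psi_i(x+\cdot)$ or to $\Psi_i(x+a_i\,\cdot)$. By \eqref{eq:disc}, we may replace the product by $F(\exp(g(n)Y)\Gamma)$ at a cost of $O(e^{-2Q_k})$. Here $F$ has size at most $Q$ and $u\mapsto\exp(uY)$ is $e^Q$-Lipschitz, for some $Q$ with $2Q_k\le Q\le Q_k^{O(1)}$.

For small $c$ we have $Q^{C_2}\le\log N$. Split $(N,2N]$ into intervals of length $\asymp N^{1-\eta}$ and apply Proposition \ref{prop:all} on each. This bounds the difference by $O(e^{-2Q_k})$, which is a contradiction for large $N$.
\end{proof}

\section{Open questions}\label{sec:open}

The most natural statement that we do not reach is the following.

\begin{question}
Does Corollary B1 hold with $W(t)=t$ for every independent family with Property (F)?
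\end{question}

Example \ref{ex:scale} prevents a comparison with the cube at every scale. It does not prevent a comparison with the continuous curve.

\begin{question}
Does Theorem B(ii) hold in every rank, with $\bg$ in place of $g$?
\end{question}

Our proof uses rank one to start the induction in Proposition \ref{prop:global}. In higher rank the conclusion of that proposition can fail, because some $f_i-f_j$ may grow much more slowly than the others.

\begin{question}
Does a bound of the form $1/\log_CX$ hold in Theorem A without the rationality assumption? Does it hold when the span of the $f_i$ also contains jointly intersective polynomials?
\end{question}

\end{document}
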